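\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\tsp}{\mathrm{tsp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\crowd}{\mathrm{cr}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\hubs}{\mathcal{B}}

\title{Approximating TSP in minor-free metrics without the graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite metric is \emph{planar} if it records the distances between some of the vertices of an edge-weighted planar graph. The Traveling Salesman Problem has an efficient approximation scheme in planar metrics, and more generally in $K_h$-minor-free metrics. However, the known schemes take the graph as input, and recovering a planar graph from the distances was recently shown to be NP-hard.

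We show that the graph is not needed. Given only the distance matrix of an arbitrary metric, our algorithm finds in time $f(h,\eps)$ times a polynomial a tour of length at most $D+\eps$ times the optimum, where $D$ is the least distortion with which the metric embeds into a $K_h$-minor-free graph. A loss proportional to $D-1$ is unavoidable unless $\mathrm{P}=\mathrm{NP}$.

The algorithm replaces the unknown vertices of the graph with virtual ones that it finds greedily. The graph appears only in the analysis, through a bound on its metric weak coloring numbers.
\end{abstract}

\section{Introduction}

We study the metric \textsc{Traveling Salesman Problem} (TSP). The input is the distance matrix of a finite metric space $(X,d)$, and the task is to find a shortest tour through all points of $X$. We write $\tsp(X)$ for the length of such a tour. In general metrics the problem is APX-hard~\cite{PY93}, and the ratio $3/2$ of Christofides and Serdyukov~\cite{Chr76,Ser78} has been improved only by a tiny constant~\cite{KKO21,GKL24}.

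Much better algorithms exist for two families of metrics. For both there is an \emph{efficient polynomial-time approximation scheme} (EPTAS), which finds a $(1+\eps)$-approximate tour in time $f(\eps)$ times a fixed polynomial. The first family consists of low-dimensional metrics. Here the schemes for Euclidean space~\cite{Aro98,Mit99} were extended to metrics of bounded doubling dimension~\cite{BGK16,Got15}, and these extensions need nothing but the distances.

The second family consists of metrics that come from sparse graphs. Schemes for planar graphs~\cite{GKP95,AGKKW98,Kle08} were extended to graphs excluding a fixed minor~\cite{DHK11,BLW17}. The case where $X$ is only a subset of the vertices is considerably harder. It was solved by Klein~\cite{Kle06} for planar graphs, and by Le~\cite{Le20} and Cohen-Addad, Filtser, Klein, and Le~\cite{CFKL20} for minor-free graphs. The recent low-treewidth embeddings of Le~\cite{Le26} give another route to such schemes. All of these algorithms operate on the graph.

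This is a real restriction, because the vertices outside $X$ cannot be read off the distances. Answering a question of Linial and Rabinovich, Dhar et al.~\cite{DKKLLW26} proved that it is NP-hard to decide whether a given metric comes from a planar graph. Even when an error of $1+\eps$ is allowed, their algorithm for finding a graph takes exponential time. It is thus natural to ask whether planarity of the metric alone makes TSP easy to approximate. To the best of our knowledge, for a planar metric given by its distance matrix, no polynomial-time guarantee better than the one for general metrics was known.

We answer this question for every excluded minor. We also allow the distances to be inexact.

\begin{definition}
A metric $(X,d)$ is \emph{$(h,D)$-representable} if there is an edge-weighted $K_h$-minor-free graph $G$ with $X\subseteq V(G)$ such that
\[ \dist_G(x,y)\le d(x,y)\le D\cdot \dist_G(x,y)\qquad\text{for all }x,y\in X. \]
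The infimum of such $D$ is denoted by $c_h(X)$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an integer $h\ge3$, a rational $\eps>0$, and the distance matrix of any finite metric $(X,d)$, returns with probability at least $2/3$ a tour of length at most
\[ \bigl(c_h(X)+\eps\bigr)\cdot\tsp(X). \]
Its running time is $f(h,\eps)$ times a fixed polynomial in the input size, for a computable function $f$.
\end{theorem}

The ratio is the one we would get by running the scheme of~\cite{CFKL20} on a best possible graph $G$, although the algorithm sees neither $G$ nor $c_h(X)$. We have not tried to optimize $f$.

\begin{corollary}
For every $h$, TSP has a randomized EPTAS on $K_h$-minor-free metrics, and in particular on planar metrics, when only the distance matrix is given.
\end{corollary}

Even when the graph is given, this is a new proof of the existence of an EPTAS. It uses neither the structure theorem for excluded minors nor contraction decompositions. The following simple observation shows that the dependence on the distortion is optimal up to the constant in front of $D-1$.

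\begin{proposition}
There is $\beta>0$ such that for every rational $D\in(1,2]$ it is NP-hard to approximate TSP within $1+\beta(D-1)$ on $(3,D)$-representable metrics.
\end{proposition}
\begin{proof}
For some $\beta>0$ it is NP-hard to approximate TSP with distances in $\{1,2\}$ within $1+\beta$~\cite{PY93}. Take such an instance on $n$ points and replace the distance $2$ by $D$. A star with edges of length $1/2$ shows that the new metric is $(3,D)$-representable. A tour with $k$ long edges has length $n+(D-1)k$. If it is within a factor $1+\beta(D-1)$ of an optimal tour, which has $k^*$ long edges, then $k\le k^*+\beta(n+k^*)$. Hence $n+k\le(1+\beta)(n+k^*)$.
\end{proof}

\subsection{Our techniques: virtual hubs}

We reduce TSP in an arbitrary metric to instances that are complicated only at their largest scales. We then cut each such instance into doubling pieces. The excluded minor is used only to find the cuts.

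\paragraph{Hubs.}
A tour needs very little from a vertex $z\in V(G)\setminus X$: it must be possible to shortcut a visit to $z$. So we may treat any function $f$ with $f(p)+f(q)\ge d(p,q)$ as the distance function of a virtual vertex. Such functions are familiar from the theory of tight spans~\cite{Dre84}. We only need those of a special form.

\begin{definition}
For a nonempty set $B$ in a metric space, the \emph{hub} of $B$ is the function
\[ f_B(p)=\tfrac12\diam(B)+d(p,B). \]
For a nonempty family $\hubs$ of such sets, we write $g_\hubs=\min_{B\in\hubs}f_B$.
\end{definition}

Both $f_B$ and $g_\hubs$ are $1$-Lipschitz, and the triangle inequality gives
\begin{equation}\label{eq:hub}
f_B(p)+f_B(q)\ge d(p,q)\qquad\text{for all }p,q.
\end{equation}
Suppose that moving between hubs is free. Then an edge $uv$ with $g_\hubs(u)+g_\hubs(v)\approx d(u,v)$ can be replaced by two edges to hubs. Our central statement, proved in Section~\ref{sec:hubs}, is that one can find few hubs such that the remaining edges form components of bounded size.

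\begin{theorem}\label{thm:hubs}
For all $h$ and $\sigma,\eta\in(0,1)$ there is $r=r(h,\sigma,\eta)$ such that the following holds. Given $D\in[1,2]$ and an $(h,D)$-representable metric $(N,d)$ of diameter at most $1$, one can find in fixed-parameter time a family $\hubs$ of at most $1+\eta|N|$ subsets of $N$ such that $g=g_\hubs$ satisfies $g\le 1$ and the graph
\[ H_g=\bigl(N,\ \{uv : g(u)+g(v)>D\cdot d(u,v)+8\sigma\}\bigr) \]
has no component with more than $r$ vertices.
\end{theorem}

The algorithm tries to break $H_g$ apart with balanced separators. If it fails, it obtains a shallow clique minor of polylogarithmic size. We show that this minor contains a set whose hub decreases $g$ at many points, and such a decrease cannot happen often. The proof of this implication rests on the metric weak coloring numbers of Bourneuf and Pilipczuk~\cite{BP25}.

\paragraph{Thin metrics.}
Theorem~\ref{thm:hubs} has an additive error, so it helps only when the small scales are already under control.

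\begin{definition}
A metric $(Y,d)$ is \emph{$Q$-thin}, for $Q\ge1$, if it has diameter at most $1$ and $\tsp(S)\le Q\cdot\diam(S)$ for every $S\subseteq Y$ with $\diam(S)\le1/Q$.
\end{definition}

A thin metric need not be doubling: the uniform metric is thin. However, the pieces given by Theorem~\ref{thm:hubs} are doubling. Recall that the \emph{doubling constant} is the least $\lambda$ such that every ball is covered by $\lambda$ balls of half the radius. We use the following result as a black box.

\begin{theorem}[Gottlieb~\cite{Got15}, building on~\cite{BGK16,BG13}]\label{thm:doubling}
In metrics of doubling constant at most $\lambda$, a randomized algorithm finds a $(1+\delta)$-approximate tour in time $f(\lambda,\delta)$ times a fixed polynomial.
\end{theorem}

This is our only use of randomness. By repetition, we may assume that all our calls to this algorithm succeed. If one uses the earlier scheme of~\cite{BGK16} instead, Theorem~\ref{thm:main} still holds with a running time that is polynomial for fixed $h$ and $\eps$. In Section~\ref{sec:thin} we prove the following.

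\begin{theorem}\label{thm:thin}
Given $h$, $Q$, $\delta\in(0,1)$, $D\in[1,2]$, and a $Q$-thin $(h,D)$-representable metric, one can find a $(D+\delta)$-approximate tour in randomized fixed-parameter time.
\end{theorem}

\paragraph{Removing the scales.}
A \emph{truncation} of $(X,d)$ is a metric of the form $(U,\min(d/\lambda,1))$ with $U\subseteq X$ and $\lambda>0$. The last step, proved in Section~\ref{sec:scales}, holds in every metric.

\begin{theorem}\label{thm:scales}
For every $\delta\in(0,1)$ there are $Q=Q(\delta)$ and a fixed-parameter algorithm that, given a metric $(X,d)$, calls a subroutine on $Q$-thin truncations of $X$ and returns a tour of $X$. If every call returns an $\alpha$-approximate tour, where $\alpha\le3$, then the output is $(\alpha+\delta)$-approximate.
\end{theorem}

The plan of removing dense regions from the smallest scale upwards is due to Bartal, Gottlieb, and Krauthgamer~\cite{BGK16}. Their bound on the cost of a removal relies on the doubling property. We rely instead on a packing inequality (Lemma~\ref{lem:crowds}), which is in the spirit of Jones's traveling salesman theorem~\cite{Jon90} and of the potential arguments for light spanners~\cite{BLW17}. The main theorem now follows.

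\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\eps<1$ and put $\delta=\eps/3$. Every truncation $(U,\min(d/\lambda,1))$ of an $(h,D)$-representable metric is $(h+1,D)$-representable: divide the lengths in $G$ by $\lambda$ and add a vertex joined to every point of $U$ by an edge of length $1/2$.

For each $D\in\{1+\delta,1+2\delta,\dots\}\cap[1,2]$, run Theorem~\ref{thm:scales} with Theorem~\ref{thm:thin} for $h+1$ and $D$ as the subroutine. Discard a run if the subroutine fails or exceeds its time bound. Return the shortest of the resulting tours and of the $2$-approximate tour obtained by doubling a minimum spanning tree. If $c_h(X)\ge2-\delta$, the last tour is good enough. Otherwise some $D$ on the list satisfies $c_h(X)<D\le c_h(X)+\delta$, and its run has ratio at most $D+2\delta\le c_h(X)+\eps$.
\end{proof}

\paragraph{Notation.}
All input numbers are rational, and logarithms are in base $2$. \emph{Fixed-parameter time} means a computable function of the parameters ($h,Q,\delta,\sigma,\eta$, as applicable) times a fixed polynomial in the input size. A set is \emph{$t$-separated} if its points are pairwise at distance more than $t$. A \emph{$t$-net} is a maximal $t$-separated subset. Note that $\tsp(S)\le\tsp(S')$ for $S\subseteq S'$.

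A multigraph is \emph{Eulerian on $V$} if it has vertex set $V$, is connected, and has only even degrees. Loops are discarded. Such a multigraph can be shortcut to a tour of $V$ that is no longer. Its image under a surjection $V\to V'$ is Eulerian on $V'$. We often use the standard patching argument (cf.~\cite{Aro98}) in the following form.

\begin{lemma}\label{lem:patch}
Let $T$ be Eulerian on $V$ and let $E_0$ be a set of its edges. Let $F$ be a graph on $V$ in which the two ends of every edge of $E_0$ are connected. Then $T-E_0$ can be made Eulerian on $V$ by adding each edge of $F$ at most twice.
\end{lemma}
\begin{proof}
The multigraph $T-E_0+F$ is connected and has the same degree parities as $E_0+F$. So each component of $F$ contains an even number of its odd vertices, and a subset of the edges of $F$ corrects all parities.
\end{proof}

\section{Finding hubs}\label{sec:hubs}

The proof of Theorem~\ref{thm:hubs} needs two known results. Let $\mathcal P$ be a partition of the vertex set of an edge-weighted graph $G$, and let $\preceq$ be a total order on $\mathcal P$. A part $Z$ is \emph{weakly $\ell$-reachable} from a part $Z'$ if some path of length at most $\ell$ leads from $Z'$ to $Z$ and meets only parts that are $\succeq Z$.

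\begin{theorem}[Bourneuf and Pilipczuk~\cite{BP25}]\label{thm:wcol}
For every edge-weighted $K_h$-minor-free graph $G$ and every $\rho>0$, there is an ordered partition of $V(G)$ into parts of diameter at most $\rho$ such that, for every $\ell>\rho$, at most
\[ \binom{h-2+2\lceil 4h\ell/\rho\rceil}{h-1}\,(12+8\ell/\rho)\,(h-1)=\Oh_h\bigl((\ell/\rho)^h\bigr) \]
parts are weakly $\ell$-reachable from any one part.
\end{theorem}

A \emph{$K_t$-model of depth $s$} in an unweighted graph consists of $t$ disjoint, pairwise adjacent vertex sets, called \emph{branch sets}, each inducing a connected subgraph of radius at most $s$.

\begin{theorem}[Plotkin, Rao, and Smith~\cite{PRS94}; see also~\cite{Wul11}]\label{thm:prs}
For an absolute constant $c_0$, there is a polynomial-time algorithm that, given a graph on $m\ge2$ vertices and positive integers $\ell$ and $t$, returns one of the following:
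\begin{itemize}
\item a $K_t$-model of depth at most $c_0\ell\log m$; or
\item a set of at most $c_0(m/\ell+\ell t^2\log m)$ vertices whose removal leaves components with at most $2m/3$ vertices.
\end{itemize}
\end{theorem}

Fix $(N,d)$, $h$, $D$, $\sigma$, and $\eta$ as in Theorem~\ref{thm:hubs}, and put $k=\lceil 2/(\eta\sigma)\rceil$. Given $g\colon N\to[0,1]$, call $B\subseteq N$ \emph{improving} if $|B|=k$ and
\[ g(v)\ge\tfrac12\diam(B)+\sigma\qquad\text{for all }v\in B. \]
Replacing $g$ by $\min(g,f_B)$ then decreases $\sum_{v\in N}g(v)$ by at least $k\sigma$.

The next lemma is the only place where the graph $G$ is used. Its second half adapts the usual argument that weak coloring numbers bound shallow minors~\cite{Zhu09}.

\begin{lemma}\label{lem:improve}
There is a computable $b=b(h,\sigma,k)$ such that the following holds for all $g\colon N\to[0,1]$, $S\subseteq N$, and $s\ge1$. If $H_g[S]$ has a $K_t$-model of depth $s$ with $t>bs^h$, then $S$ contains an improving set.
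\end{lemma}
\begin{proof}
Assume that $S$ contains no improving set. Let $G$ witness that $N$ is $(h,D)$-representable, and apply Theorem~\ref{thm:wcol} to $G$ with $\rho=\sigma$.

For each edge $uv$ of $H_g[S]$, fix a shortest $u$--$v$ path $P_{uv}$ in $G$. Its length is at most $d(u,v)\le1$. Let $Z_{uv}$ be the $\preceq$-least part that it meets. By the definition of $H_g$,
\[ g(u)+g(v)>D\bigl(\dist_G(u,Z_{uv})+\dist_G(v,Z_{uv})\bigr)+8\sigma. \]
Hence some $x\in\{u,v\}$ satisfies $g(x)>D\cdot\dist_G(x,Z_{uv})+4\sigma$. We say that every such $x$ \emph{owns} $Z_{uv}$.

\begin{claim}
Every part $Z$ has at most $k'=k(2+1/\sigma)$ owners.
\end{claim}
\begin{proof}
Group the owners $x$ by the value $i=\lceil\dist_G(x,Z)/\sigma\rceil$. There are at most $2+1/\sigma$ groups. The group with value $i$ has diameter at most $(2i+1)\sigma$ in $G$. As $D\le2$, half of its diameter in $d$ is at most $Di\sigma+\sigma$. On the other hand, each of its members satisfies
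\[ g(x)>D(i-1)\sigma+4\sigma\ge Di\sigma+2\sigma. \]
So any $k$ members of one group would form an improving set.
\end{proof}

Let $M_1,\dots,M_t$ be the branch sets. Let $Z_i$ be the least part owned by a vertex of $M_i$, or $\infty$ if there is none. Since the branch sets are pairwise adjacent, at most one $Z_i$ equals $\infty$. We may assume that $Z_i\preceq Z_t$ for all $i$. Fix $u\in M_t$.

Let $i<t$, and let $v\in M_i$ own $Z_i$. There is a $u$--$v$ path in $H_g[M_i\cup M_t]$ with at most $4s+1$ edges. For each edge $xy$ of this path, $Z_{xy}$ is owned by $x$ or $y$, so $Z_{xy}\succeq Z_i$. Thus $P_{xy}$ meets only parts that are $\succeq Z_i$. Since $v$ owns $Z_i$, there is also an edge $vv'$ with $Z_{vv'}=Z_i$. Concatenate the paths $P_{xy}$ and then follow $P_{vv'}$ until it reaches $Z_i$. This shows that $Z_i$ is weakly $(4s+2)$-reachable from the part containing $u$.

The branch sets are disjoint, so by the claim each part equals $Z_i$ for at most $k'$ indices $i$. Theorem~\ref{thm:wcol} now gives $t-1\le k'\cdot\Oh_h\bigl(((4s+2)/\sigma)^h\bigr)$. Hence $t\le bs^h$ for a suitable $b$.
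\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hubs}]
Start with $\hubs=\{\{x_0\}\}$ for an arbitrary $x_0\in N$, so that $g=g_\hubs\le1$. The algorithm proceeds in phases. A phase starts with $W=\emptyset$. While $H_g-W$ has a component with $m>r$ vertices, apply Theorem~\ref{thm:prs} to this component with
\[ \ell=\lceil\log^2m\rceil,\qquad t=\lfloor bs^h\rfloor+1,\qquad\text{where } s=\lceil c_0\ell\log m\rceil. \]
If the outcome is a separator, add it to $W$ and continue.

If the outcome is a $K_t$-model, shrink each branch set to a union of at most $t-1$ paths of length at most $s$ from its center, one for each other branch set. The new model has depth $s$, and its vertex set $S$ has size $\Oh(t^2s)=\Oh_{b,h}(\log^{6h+3}|N|)$. By Lemma~\ref{lem:improve}, $S$ contains an improving set. We find one by trying all $k$-subsets of $S$. This takes fixed-parameter time, because $(\ln x)^a\le a!\cdot x$ for all $x\ge1$ and integers $a\geq 1$. Add this set to $\hubs$, update $g$, and start a new phase.

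Initially $\sum_{v\in N}g(v)\le|N|$, and $g$ stays nonnegative. So at most $|N|/(k\sigma)\le\eta|N|/2$ improving sets are added. In the last phase, all components of $H_g-W$ end up with at most $r$ vertices.

We bound $|W|$ as in~\cite{LT80}. We have $\ell t^2\log m=\Oh_{b,h}(\log^{6h+3}m)$. So if $r$ is large enough, the separator of a component with $m>r$ vertices has size at most $2c_0m/\log^2m$. Charge it evenly to the vertices of the component. The successive components that contain a given vertex shrink by a factor of at least $3/2$, so this vertex is charged at most
\[ \sum_{i\ge0}\frac{2c_0}{(\log r+i\log(3/2))^2}=\Oh(1/\log r). \]
For large enough $r$ we get $|W|\le\eta|N|/2$.

Finally, add $\{x\}$ to $\hubs$ for each $x\in W$. This does not increase $g$, so $H_g$ gains no edges. For $x\in W$ we now have $g(x)=0$ and $g(v)\le d(x,v)$ for all $v$, so $x$ is isolated in $H_g$.
\end{proof}

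\section{Tours in thin metrics}\label{sec:thin}

We first note why the pieces will be doubling.

\begin{lemma}\label{lem:doubling}
Suppose that a metric is the union of $m$ sets $V$, each satisfying $\tsp(S)\le Q\cdot\diam(S)$ for all $S\subseteq V$, where $Q\geq 1$. Then its doubling constant is at most $4Qm$.
\end{lemma}
\begin{proof}
Consider a ball of radius $t$. Its intersection with one of the sets $V$ has a tour of length at most $2Qt$. So a $(t/2)$-net of this intersection has at most $4Q$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Let $(Y,d)$ be the input, and set
\[ \xi=\delta/30,\qquad\theta=\frac1{7Q},\qquad\sigma=\frac{\xi\theta}{16},\qquad\eta=\xi\sigma^2. \]
Let $r$ be given by Theorem~\ref{thm:hubs}. We may assume $r\ge1/\eta$. Take a $\sigma$-net $N$ of $Y$, and partition $Y$ into \emph{cells} by assigning each point to a nearest net point. Cells have diameter at most $2\sigma\le1/Q$. So they satisfy the condition of Lemma~\ref{lem:doubling}, and each has a tour of length at most $1$.

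If $|N|\le r$, then $Y$ has bounded doubling constant and Theorem~\ref{thm:doubling} finishes the proof. Otherwise apply Theorem~\ref{thm:hubs} to $N$. Since $\tsp(Y)\ge\sigma|N|$, the resulting family satisfies
\begin{equation}\label{eq:fewhubs}
|\hubs|\le2\eta|N|\le2\xi\sigma\cdot\tsp(Y).
\end{equation}
The formula for $g=g_\hubs$ defines a $1$-Lipschitz function on all of $Y$. It is at most $1$, because the family constructed in Section~\ref{sec:hubs} contains a singleton.

For each component of $H_g$, take the union of the cells of its vertices. This partitions $Y$ into \emph{pieces} $Y_1,\dots,Y_m$, with $m\ge2$. If $p$ and $q$ lie in different pieces, then their net points are not adjacent in $H_g$. As $D\le2$, we get
\begin{equation}\label{eq:cross}
g(p)+g(q)\le D\bigl(d(p,q)+2\sigma\bigr)+8\sigma+2\sigma\le D\cdot d(p,q)+14\sigma.
\end{equation}

Add a point $o$ that stands for all the hubs, and define
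\[ d^+(p,o)=g(p)+\sigma,\qquad d^+(p,q)=\min\bigl(d(p,q),\,g(p)+g(q)+2\sigma\bigr). \]
This is a metric on $Y\cup\{o\}$, since $g$ is $1$-Lipschitz, and it agrees with $d$ on each cell. By Lemma~\ref{lem:doubling}, each metric $Y_i^+=(Y_i\cup\{o\},d^+)$ has doubling constant at most $4Q(r+1)$. We compute a $(1+\xi)$-approximate tour of each $Y_i^+$ using Theorem~\ref{thm:doubling}.

\begin{claim}\label{cl:pieces}
$\sum_i\tsp(Y_i^+)\le(D+\xi)\,\tsp(Y)+6|\hubs|/\sigma$.
\end{claim}
\begin{proof}
\emph{Mark} every cell that contains a point $p$ with $g(p)\le3\theta$. For a fixed $B\in\hubs$, the points with $f_B\le3\theta$ are pairwise within distance $6\theta$, by~\eqref{eq:hub}. Their net points form a $\sigma$-separated set of diameter at most $7\theta=1/Q$. This set has a tour of length at most $1$, and hence at most $1/\sigma$ points. So at most $|\hubs|/\sigma$ cells are marked.

Let $T$ be an optimal tour of $Y$. For each $i$, mapping $Y\setminus Y_i$ to $o$ turns $T$ into a multigraph $T_i$ that is Eulerian on $Y_i^+$. An edge $pq$ of $T$ inside a piece contributes at most $d(p,q)$ to the total length of the $T_i$. An edge $pq$ between two pieces gives rise to the edges $po$ and $qo$. By~\eqref{eq:cross}, their total length is at most $D\cdot d(p,q)+16\sigma$. If $d(p,q)\ge\theta$, this is at most $(D+\xi)\,d(p,q)$.

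If $d(p,q)<\theta$, then~\eqref{eq:cross} shows that $p$ and $q$ lie in marked cells. Delete the images of all such edges and apply Lemma~\ref{lem:patch} to each $T_i$. For every marked cell in $Y_i$, the graph $F$ contains a spanning path of the cell, of length at most $1$, and one edge from the cell to $o$, of length at most $2$. This adds at most $6$ per marked cell.
\end{proof}

\begin{claim}\label{cl:lift}
Given tours of the metrics $Y_i^+$ of total length $L$, one can find a tour of $(Y,d)$ of length at most $L+4|\hubs|$.
\end{claim}
\begin{proof}
Replace each edge $pq$ with $d^+(p,q)<d(p,q)$ by the edges $po$ and $oq$. Create a vertex $z_B$ for each $B\in\hubs$, and give an edge $pz_B$ the length $f_B(p)$. Replace each edge $po$ by an edge $pz_B$ with $f_B(p)=g(p)$. The total length is at most $L$. Every point of $Y$ has even degree and is connected to some $z_B$.

Fix $y\in Y$. Join each $z_B$ to $y$ by one or two edges, so that the degree of $z_B$ becomes even. Each of these edges has length at most $2$. The multigraph is now connected. All degrees other than that of $y$ are even, so the degree of $y$ is even too. Take an Euler tour, and shortcut each passage $p,z_B,q$ using~\eqref{eq:hub}.
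\end{proof}

By the two claims and~\eqref{eq:fewhubs}, the approximation ratio is at most $(1+\xi)(D+13\xi)+\xi\le D+\delta$.
\end{proof}

\section{From arbitrary metrics to thin metrics}\label{sec:scales}

It remains to prove Theorem~\ref{thm:scales}. The first of two preparatory lemmas lets us measure the density of a region by counting.

\begin{lemma}\label{lem:strands}
Given a metric $(X,d)$ and $\gamma>0$, one can partition $X$ in polynomial time into sets, called \emph{strands}, with the following properties.
\begin{enumerate}
\item[(a)] Each strand has diameter at most $2\gamma$, and each subset of a strand has a spanning path of length at most $4\gamma$, computable in polynomial time.
\item[(b)] If $U\subseteq X$ contains $m$ strands, then every tour of $U$ has length at least $(m-1)\gamma$ in the metric $\min(d,\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Root a minimum spanning tree of $X$. Let the weight $w(x)$ be the minimum of $\gamma$ and the length of the edge from $x$ to its parent. The root has weight $\gamma$.

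Repeatedly take a deepest remaining vertex $x$ whose remaining subtree has weight at least $\gamma$. Each subtree of a child of $x$ weighs less than $\gamma$. If these subtrees together weigh at least $\gamma$, remove some of them, of total weight in $[\gamma,2\gamma)$, as a strand. Otherwise remove the whole subtree of $x$ as a strand. The process stops only when the root, and hence everything, has been removed. Each strand has weight at least $\gamma$ and lies in a tree of length less than $2\gamma$. This gives (a).

For (b), let $0<\ell<\gamma$. The tree path between two distinct points of weight more than $\ell$ contains the parent edge of one of them, which is longer than $\ell$. Since the tree is minimum, every path between the two points contains an edge longer than $\ell$. So a tour of $U$ has at least $|\{x\in U:w(x)>\ell\}|-1$ edges longer than $\ell$. Integrating over $\ell\in(0,\gamma)$ shows that its length in $\min(d,\gamma)$ is at least $w(U)-\gamma\ge(m-1)\gamma$.
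\end{proof}

For $\kappa\ge1$ and $t>0$, a \emph{crowd} is a set of at least $10\kappa$ points with diameter at most $\kappa t$. Let $\crowd_\kappa(t)$ be the largest size of a $t$-separated subset of $X$ that can be partitioned into crowds. Suppose that $P\subseteq X$ is $t$-separated and lies within distance $\kappa t/2$ of a set $C$. Grouping its points by a nearest point of $C$ gives
\begin{equation}\label{eq:crowd}
|P|\le10\kappa|C|+\crowd_\kappa(t).
\end{equation}
A single scale $t$ can have $t\cdot\crowd_\kappa(t)$ comparable to $\tsp(X)$. The next lemma shows that this happens for only few scales.

\begin{lemma}\label{lem:crowds}
If $0<t_1<t_2<\dots$ satisfy $t_{i+1}\ge20\kappa t_i$, then $\sum_it_i\cdot\crowd_\kappa(t_i)\le10\,\tsp(X)$.
\end{lemma}
\begin{proof}
Embed $X$ isometrically into a normed space. We maintain a finite family $\mathcal F$ of nonempty bounded subsets of this space. It covers $X$, and its intersection graph is connected. Its \emph{price} is the sum of the diameters of its members. Before step $i$, all members have diameter at most $t_i/10$. Initially we draw an optimal tour with straight segments and cut them into short pieces, so the price is $\tsp(X)$.

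In step $i$, put $t=t_i$ and let $P$ attain $\crowd_\kappa(t)$. For $p\in P$, let $\mathcal F_p$ consist of the members contained in the closed ball of radius $0.4t$ around $p$. These subfamilies are disjoint. Consider a path in the intersection graph from a member containing $p$ to a member containing another point of $P$. The first member on this path that is not in $\mathcal F_p$ is at distance more than $0.3t$ from $p$. So the members before it have total diameter at least $0.3t$.

For each crowd $P'$ in the partition of $P$, replace the members of $\bigcup_{p\in P'}\mathcal F_p$ by their union. The family still covers $X$ and is still connected. The new member has diameter at most $2\kappa t\le t_{i+1}/10$. The price drops by at least $0.3t|P'|-2\kappa t\ge0.1t|P'|$. Since the price stays nonnegative, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Rescale so that all nonzero distances exceed $1$. Let $K\ge10^5$ be an integer that is large in terms of $1/\delta$, and put
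\[ \Lambda=360K^2,\qquad Q=5K^4\Lambda^{K^2}. \]
We run the procedure below for each \emph{shift} $s\in\{0,\dots,K^2-1\}$ and return the best tour. Put
\[ \gamma_j=\Lambda^{jK^2-s},\qquad\theta_j=K\gamma_j,\qquad R_j=K^2\gamma_j, \]
and let $J\geq 0$ be least with $\gamma_J\ge\diam(X)$. Then $J$ is polynomial in the input size. We construct sets $X=X_0\supseteq X_1\supseteq\dots\supseteq X_J$ and \emph{zones} $U_j\subseteq X_j$.

\paragraph{Round $j$.}
Let $j<J$. We drop the index from $\gamma_j$, $\theta_j$, and $R_j$. Partition $X_j$ into strands with parameter $\gamma$. A point $x\in X_j$ is \emph{heavy} if at least $K^4$ strands contain a point within distance $R$ of $x$. Let $C$ be a $3R$-net of the set of heavy points. If $C=\emptyset$, put $U_j=\emptyset$, $X_{j+1}=X_j$, and $e_j=0$. Otherwise, for $i=1,\dots,K$, let
\[ \rho_i=4R+4i\theta,\qquad\Omega_i=\{x\in X_j:|d(x,C)-\rho_i|\le\theta\}. \]
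Choose $i$ so that the annulus $\Omega=\Omega_i$ meets as few strands as possible, and let $m$ be the number of these strands. Let $A$ be a $\gamma$-net of $\{x\in X_j:d(x,C)\le9R\}$. Its points are called \emph{anchors}, and $a(x)$ denotes an anchor nearest to $x$. Define
\[ U_j=\{x\in X_j:d(x,C)\le\rho_i\},\qquad X_{j+1}=(X_j\setminus U_j)\cup A,\qquad e_j=\theta|A|+\gamma m. \]
Then $U_j$ contains all heavy points, and $d(x,a(x))\le\gamma$ for $x\in U_j\cup\Omega$. Let $F_A$ be a spanning forest of the graph on $A$ that joins the pairs at distance at most $2\theta$. Its length is at most $2\theta|A|$.

Finally, put $U_J=X_J$. For $0\le j\le J$, let $\tau_j$ be the length of an optimal tour of $U_j$ in the metric $\min(d,2\gamma_j)$. We call the subroutine on each nonempty zone with this metric, divided by $2\gamma_j$.

\begin{claim}
These truncations are $Q$-thin.
\end{claim}
\begin{proof}
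First let $S\subseteq X_{i+1}$ have at least two points and diameter at most $\gamma_i$. The anchors of round $i$ are $\gamma_i$-separated, so $S$ contains a point that is not an anchor. This point lies outside $U_i$, so it is not heavy. Hence $S$ meets fewer than $K^4$ strands of round $i$, and Lemma~\ref{lem:strands}(a) gives $\tsp(S)\le5K^4\gamma_i$.

Now let $S\subseteq U_j$ have at least two points and diameter $t\le2\gamma_j/Q$. Then $\gamma_0\le1<t\le\gamma_j/\Lambda^{K^2}$. So $\gamma_{i-1}<t\le\gamma_i$ for some $1\le i<j$. As $S\subseteq X_{i+1}$, we get $\tsp(S)\le5K^4\gamma_i\le Qt$.
\end{proof}

\begin{claim}\label{cl:glue}
Let $j<J$. Given a tour of $X_{j+1}$ of length $L$ and a tour of $U_j$ of length $L'$ in $\min(d,2\gamma_j)$, one can find a tour of $X_j$ of length at most $L+L'+5e_j$.
\end{claim}
\begin{proof}
Assume $U_j\ne\emptyset$. Break the tour of $U_j$ into paths by deleting its edges longer than $2\gamma$, or an arbitrary edge if there is none. Extend each path, with ends $x$ and $y$, to a closed walk by the edges $xa(x)$, $ya(y)$, and a \emph{closing edge} $a(x)a(y)$. Together with the tour of $X_{j+1}$, these walks are Eulerian on $X_j$. Without the closing edges, the total length is at most $L+L'+2\gamma$.

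Consecutive points of a path have anchors at distance at most $4\gamma\le2\theta$. So the ends of each closing edge are connected in $F_A$. By Lemma~\ref{lem:patch}, we can remove the closing edges at a cost of at most $4\theta|A|$.
\end{proof}

To bound $\sum_j\tau_j$, we split a tour round by round. A long edge may be moved in many rounds, so we pay for these moves in advance. Let $\varphi(x)=\min(1,\max(0,2x-1))$, and define the \emph{$j$-cost} of an edge of length $\ell$ as
\[ \psi_j(\ell)=\ell+\sum_{i=j}^{J-1}6\gamma_i\,\varphi(\ell/\theta_i). \]
The $i$-th term has slope $12/K$ on $[\theta_i/2,\theta_i]$ and is constant elsewhere, and these intervals are disjoint. So $\psi_j$ is $(1+12/K)$-Lipschitz, and in particular $2$-Lipschitz, with $\psi_j(0)=0$. Moreover, $\psi_j(\ell)\ge\psi_{j+1}(\ell)\ge\ell$, and $\psi_j(\ell)=\psi_{j+1}(\ell)+6\gamma_j$ for $\ell\ge\theta_j$.

Let $\OPT_j$ be the least $j$-cost of a multigraph that is Eulerian on $X_j$. Then $\OPT_0\le(1+12/K)\,\tsp(X)$ and $\OPT_J=\tau_J$.

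\begin{claim}\label{cl:split}
For $j<J$ we have $\OPT_{j+1}+\tau_j\le\OPT_j+30e_j$.
\end{claim}
\begin{proof}
Assume $U_j\ne\emptyset$, and let $T$ attain $\OPT_j$. An edge of $T$ with an end in $U_j$ is \emph{long} if its length exceeds $\theta$. Otherwise it is \emph{inner} if both ends are in $U_j$, and \emph{crossing} if only one is. Both ends of a crossing edge lie in $\Omega$.

We first build a multigraph on $X_{j+1}$. Map each $x\in U_j$ to $a(x)$ and keep the other points. The image of $T$ is Eulerian on $X_{j+1}$. The $(j+1)$-cost of a long edge grows by at most $4\gamma$.

Let $F$ consist of $F_A$ and, for each strand that meets $\Omega\setminus U_j$, a path through its points in $\Omega\setminus U_j$ and an edge from one of these points to its anchor. Then $F$ has length at most $2\theta|A|+5\gamma m$. Every $y\in\Omega\setminus U_j$ is connected to $a(y)$ in $F$, because the anchors of two such points in one strand are at distance at most $4\gamma$. For an inner or crossing edge $xy$ we have $d(a(x),a(y))\le2\theta$. So the ends of its image are connected in $F$. By Lemma~\ref{lem:patch}, we can delete the images of all inner and crossing edges at an additional $(j+1)$-cost of at most $8\theta|A|+20\gamma m$.

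Next we build a tour of $U_j$. Extend the metric $\min(d,2\gamma)$ on $U_j$ by a point $o$ at distance $\gamma$ from every point, and map $X_j\setminus U_j$ to $o$. The image of $T$ is Eulerian and spans $U_j$. Inner edges do not get longer, and the image of a long edge has length at most $2\gamma$. If there are crossing edges, delete their images using Lemma~\ref{lem:patch}. Here $F$ contains, for each strand that meets $\Omega\cap U_j$, a path through its points in $\Omega\cap U_j$ and an edge from one of them to $o$. This costs at most $10\gamma m$. Then shortcut $o$.

Now add the two bounds. A long edge of length $\ell$ contributes at most $\psi_{j+1}(\ell)+6\gamma=\psi_j(\ell)$. Every other edge of $T$ contributes to at most one of the two multigraphs, and by at most its $j$-cost. The patches cost at most $8\theta|A|+30\gamma m\le30e_j$.
\end{proof}

It remains to bound the errors $e_j$. With crowds taken in the original metric $X$, put
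\[ \Delta(\gamma)=\gamma\cdot\crowd_{18K^2}(\gamma)+K^2\gamma\cdot\crowd_{18}(K^2\gamma). \]

\begin{claim}\label{cl:error}
For $j<J$ we have $e_j\le720\,\tau_j/K+K\Delta(\gamma_j)$.
\end{claim}
\begin{proof}
Assume $C\ne\emptyset$. The balls of radius $R$ around the points of $C$ are pairwise at distance more than $R>2\gamma$. So no strand meets two of them. Each ball meets at least $K^4$ strands, and these strands lie in $U_j$. Lemma~\ref{lem:strands}(b) gives $\tau_j\ge K^4\gamma|C|/2$.

Let $P$ be an $R$-net of $\{x\in X_j:3R<d(x,C)\le9R\}$. This set contains all $K$ annuli and no heavy point, so it meets at most $K^4|P|$ strands. Distinct annuli are at distance at least $2\theta>2\gamma$, so no strand meets two of them. Hence $m\le K^3|P|$. By~\eqref{eq:crowd},
\[ |A|\le180K^2|C|+\crowd_{18K^2}(\gamma),\qquad|P|\le180|C|+\crowd_{18}(R). \]
Therefore $e_j\le K\gamma|A|+K^3\gamma|P|\le360K^3\gamma|C|+K\Delta(\gamma)$, and the claim follows.
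\end{proof}

Over all shifts $s$ and rounds $j$, the numbers $\gamma_j$ are distinct powers of $\Lambda=20\cdot18K^2$. Two applications of Lemma~\ref{lem:crowds} show that the values $\Delta(\gamma_j)$ sum to at most $20\,\tsp(X)$. So some shift has $\sum_j\Delta(\gamma_j)\le20\,\tsp(X)/K^2$. For this shift, put $\tau=\sum_{j\le J}\tau_j$ and $e=\sum_{j<J}e_j$. Claims~\ref{cl:split} and~\ref{cl:error} give
\[ \tau\le(1+12/K)\,\tsp(X)+30e,\qquad e\le\bigl(720\,\tau+20\,\tsp(X)\bigr)/K. \]
Since $K\ge10^5$, it follows that $\tau\le2\,\tsp(X)$. Hence $e=\Oh(1/K)\,\tsp(X)$ and $\tau\le(1+\Oh(1/K))\,\tsp(X)$.

Start from the tour of $U_J=X_J$, where the truncation has no effect, and apply Claim~\ref{cl:glue} for $j=J-1,\dots,0$. We obtain a tour of $X$ of length at most $\alpha\tau+5e\le(\alpha+\Oh(1/K))\,\tsp(X)$. This is at most $(\alpha+\delta)\,\tsp(X)$ when $K$ is large enough.
\end{proof}

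\end{document}
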